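\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\title[Lie ring actions]{Lie ring actions on abelian groups\\ in finite-dimensional theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{hypothesis}{Hypothesis}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{abstract}
We prove that, in any finite-dimensional theory, a faithful and definably irreducible module for an infinite Lie ring is a finite dimensional vector space over a definable field, on which the Lie ring acts linearly. In particular, every infinite definably simple Lie ring in such a theory is a finite dimensional simple Lie algebra over a definable field. This settles the Cherlin--Zilber problem for Lie rings in finite-dimensional theories, which Invitti \cite{Invitti} had solved in characteristic $0$. No connectedness, stability, or restriction on the characteristic is assumed, so the result applies, for example, to supersimple theories of finite rank. The proof adapts the method of weights and enveloping algebras introduced by Borovik \cite{Borovik} for actions of algebraic groups.
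\end{abstract}

\maketitle

\section*{Preamble}

\begin{flushright}
\emph{Bring out number, weight \& measure in a year of dearth.}\\
William Blake, \emph{Proverbs of Hell}
\end{flushright}

\bigskip

The Cherlin--Zilber Conjecture predicts that an infinite simple group of finite Morley rank is algebraic. There is a parallel question about Lie rings, that is, abelian groups with a biadditive alternating bracket satisfying the Jacobi identity. No field is given in advance, and the task is to find one:
\begin{quote}
Is an infinite simple Lie ring with a good notion of dimension a finite dimensional Lie algebra over a definable field?
\end{quote}
Work on this question has gone in two directions.
\begin{itemize}
\item \emph{Finite Morley rank.} Here the affirmative answer in characteristic $0$ goes back to Zilber and Nesin \cite{Nesin}. In positive characteristic, apart from small primes, Rosengarten \cite{Rosengarten} treated ranks up to $3$. Deloro and Tindzogho Ntsiri \cite{DTN} treated rank $4$ and conjectured an affirmative answer in large characteristic.
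\item \emph{Finite-dimensional theories.} This much wider setting, due to Wagner \cite{Wagner}, includes theories of finite Lascar rank, supersimple theories of finite rank, and $o$-minimal expansions of groups. Invitti \cite{Invitti} answered the question there in characteristic $0$. He also studied dimensions up to $4$ in the NIP or connected case, and actions of abelian, nilpotent and soluble Lie rings.
\end{itemize}

This paper answers the question in the wider setting, in all dimensions and all characteristics. The answer comes from a theorem on arbitrary irreducible modules.

The plan is borrowed from Borovik's proof \cite{Borovik} that irreducible modules of finite Morley rank for algebraic groups are linear. In characteristic $0$ the integers are an infinite supply of scalars, but in characteristic $p$ the scalars have to be manufactured. Borovik does this in three moves. Commuting semisimple operators split the module into weight spaces, whose number is bounded by the rank. This bound forces the enveloping algebra to be a matrix algebra. Finally, the centre of that algebra provides the scalars.

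His semisimple operators lie in finite subgroups of a known group. Our Lie ring is unknown, and the usual tools of finite Morley rank are missing as well. There are no connected components and no descending chain condition, and a definable field need not contain more than finitely many roots of unity. Weight and dimension, as in the epigraph, are about all that we have. They turn out to be enough.

\section{A more technical introduction}

\subsection{Finite-dimensional theories}

In a \emph{finite-dimensional theory} \cite{Wagner}, every nonempty interpretable set has a dimension in $\mathbb{N}$, subject to natural axioms. We say `definable' for `interpretable with parameters'. Only the following consequences of the axioms will be used.
\begin{itemize}
\item Definably isomorphic groups have the same dimension.
\item If $B\leqslant A$ are definable abelian groups, then $\dim A=\dim B+\dim A/B$.
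\item A definable group has dimension $0$ if and only if it is finite.
\end{itemize}
Dimension over a field $K$ is written $\dim_K$. If $K$ is infinite and definable, then every definable $K$-vector space is finite dimensional, because $\dim K^r=r\dim K$.

The hypotheses of Theorems \ref{th:linear} and \ref{th:simple} pass to elementary extensions, and their conclusions descend. We therefore work in an $\aleph_1$-saturated model.

\subsection{Some terminology for Lie ring actions}

Endomorphisms are written on the left, and rings of endomorphisms contain $1$. An additive group of endomorphisms of $V$ is \emph{definable} if both the group and its action are definable. A Lie ring $L$ acts on $V$ \emph{definably irreducibly} if the only definable $L$-invariant subgroups are $0$ and $V$. A Lie ring is \emph{definably simple} if it is nonabelian and has no proper nonzero definable ideals.

When $L$ acts faithfully we identify it with its image in $\End V$. The subring $R$ of $\End V$ generated by $L$ is the \emph{enveloping ring}. The ring $D$ of all endomorphisms of $V$ that commute with $L$ is the \emph{commutant}. The commutant of the adjoint action is the \emph{centroid} of $L$.

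\subsection{Linearisation of actions of Lie rings}

\begin{theorem}\label{th:linear}
In a finite-dimensional theory, let $L$ be an infinite definable Lie ring acting definably, faithfully, and definably irreducibly on a definable abelian group $V$. Then the commutant is a definable division ring, its centre $K$ is infinite, and $V$ is a finite dimensional $K$-vector space on which $L$ acts linearly.
\end{theorem}

Earlier linearisation theorems, such as \cite[Theorem 1.2]{MP} and \cite{Deloro}, start from an infinite supply of commuting endomorphisms. The point of Theorem \ref{th:linear} is that for Lie rings this supply always exists.

\subsection{Simple Lie rings}

\begin{theorem}\label{th:simple}
Let $L$ be an infinite definably simple Lie ring in a finite-dimensional theory. Then the centroid of $L$ is an infinite definable field $K$, and $L$ is a finite dimensional central simple Lie algebra over $K$.
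\end{theorem}

Thus $L$ is a $K$-form of a simple Lie algebra over the algebraic closure of $K$. In characteristic $p>3$ that algebra is of classical, Cartan, or Melikian type, by the classification completed in \cite{PS}. This classification is not used in our proofs.

Theories of finite Morley rank are finite-dimensional, so the conjecture of \cite{DTN} is a special case. The wider setting also has consequences for finite objects.

\begin{corollary}\label{cor:finite}
Let $\mathcal{C}$ be a class of finite simple nonabelian Lie rings. Suppose that every infinite ultraproduct of members of $\mathcal{C}$ has a finite-dimensional theory, for instance a supersimple theory of finite rank. Then the members of $\mathcal{C}$ have bounded dimension over their centroids.
\end{corollary}

\subsection{Tori and their weights}

Almost all the work takes place in the following situation.

\begin{hypothesis}\label{hyp}
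The pair $(L,V)$ is as in Theorem \emph{\ref{th:linear}}, and $pV=0$ for a prime $p$.
\end{hypothesis}

Let $\cL_k$ be the additive group generated by the endomorphisms $x^{p^j}$ with $x\in L$ and $0\leqslant j\leqslant k$. We shall see that $\cL_k$ is a definable Lie ring. The union $\cL$ of the $\cL_k$ is the \emph{restricted hull} of $L$.

If $A$ is an additive group of commuting endomorphisms of $V$, then $a\mapsto a^{p^j}$ is additive on $A$, and we write $A^{[p^j]}$ for its image. A \emph{pretorus} is a definable subgroup $\ft$ of some $\cL_k$ whose elements commute and for which every $\ft^{[p^j]}$ is infinite.

\begin{theorem}\label{th:torus}
Under Hypothesis \emph{\ref{hyp}}, there is a pretorus.
\end{theorem}

A pretorus splits $V$ and $L$ into weight spaces, and each nonzero weight space comes with a field of its own. The next theorem compares these fields. Call a ring \emph{locally definable} if it is the union of an increasing sequence of definable sets, on each of which the ring operations are definable.

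\begin{theorem}[Three Fields Theorem]\label{th:three}
Let $S$ be a locally definable commutative ring of characteristic $p$, generated by three infinite definable subfields $E_1,E_2,E_3$ that contain its identity. Let $\ft$ be a definable abelian group, and let $\alpha_i\colon\ft\to E_i$ be definable additive maps. Suppose that $\alpha_i(\ft)$ generates $E_i$ as a ring for each $i$, and that
\[
\alpha_1+\alpha_2+\alpha_3=0.
\]
Then $S$ is finite dimensional over $E_1$.
\end{theorem}

Sections \ref{sec:almost} and \ref{sec:envelope} are preparatory. Theorems \ref{th:torus} and \ref{th:three} are proved in Sections \ref{sec:torus} and \ref{sec:weights}, and are combined in Section \ref{sec:linear}.

\section{Doing without connected components}\label{sec:almost}

\subsection{Uniformity}

For subgroups $A,B$ of an abelian group, write $A\lesssim B$ if $A\cap B$ has finite index in $A$. Write $A\sim B$ if also $B\lesssim A$.

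Given a family of definable subgroups of a definable abelian group, a \emph{maximal sum} of the family is a finite sum $W$ of its members of largest possible dimension. Then $A\lesssim W$ for every member $A$.

\begin{lemma}\label{lem:uniform}
In a uniformly definable family of subgroups of a definable abelian group $A$, the finite indices are bounded, and so are the finite orders.
\end{lemma}

\begin{proof}
Suppose that the finite indices are unbounded, and put $r=\dim A+1$. For any $m$, choosing members $B_1,\dots,B_r$ with rapidly growing finite indices makes all indices in the chain
\[
A\geqslant B_1\geqslant B_1\cap B_2\geqslant\dots\geqslant B_1\cap\dots\cap B_r
\]
larger than $m$. By saturation they can all be made infinite. Then the dimension drops $r$ times, which is impossible. For orders, use sums in place of intersections.
\end{proof}

Consequently, conditions such as `$xV$ is finite' and `$Lv\lesssim W$' are definable in $x$ and $v$. We use this without further comment.

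\subsection{Families of maps of bounded rank}

\begin{lemma}\label{lem:rank}
Let $N$ be an additive group of linear maps $A\to B$ between vector spaces over a field, all of rank at most $c$. Then there are $z_1,\dots,z_m\in N$ such that every $z\in N$ maps $\bigcap_j\ker z_j$ into $\sum_j z_jA$.
\end{lemma}

\begin{proof}
Otherwise we can choose, for $j=1,\dots,c+1$, elements $z_j\in N$ and $a_j\in\bigcap_{l<j}\ker z_l$ with $z_ja_j\notin\sum_{l<j}z_lA$. Choose linear forms $f_j$ vanishing on $\sum_{l<j}z_lA$, with $f_j(z_ja_j)=1$.

Put $z=\sum\epsilon_lz_l$ with $\epsilon_l\in\{0,1\}$. The entry $f_i(za_j)$ involves only those $\epsilon_l$ with $l\geqslant\max(i,j)$. So in the principal submatrix with indices $j,\dots,c+1$, the coefficient $\epsilon_j$ occurs only in position $(j,j)$, where its multiplier is $1$. Choosing $\epsilon_{c+1},\dots,\epsilon_1$ in turn, we make all these submatrices nonsingular. Then $z$ has rank greater than $c$, a contradiction.
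\end{proof}

For a biadditive map $\beta$, we denote by $\beta(A,B)$ the \emph{subgroup generated} by its values on $A\times B$. The same convention applies to expressions such as $LV$ and $[A,B]$.

\begin{lemma}\label{lem:bi}
Let $\beta\colon A\times B\to C$ be a definable biadditive map of elementary abelian $p$-groups.
\begin{itemize}
\item[(a)] If every $\beta(a,B)$ is finite, then $\beta(A,B_0)$ is finite for some definable subgroup $B_0$ of finite index in $B$.
\item[(b)] If every $\beta(a,B)$ and every $\beta(A,b)$ is finite, then $\beta(A,B)$ is finite.
\item[(c)] The group $\beta(A,B)$ is always definable.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the maps $\beta(a,\cdot)$ have bounded rank over $\bF_p$ by Lemma \ref{lem:uniform}, and Lemma \ref{lem:rank} applies. For (b), add to $\beta(A,B_0)$ the groups $\beta(A,b)$ for $b$ in a transversal of $B_0$. For (c), apply (b) modulo a maximal sum of the groups $\beta(a,B)$ and $\beta(A,b)$.
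\end{proof}

\begin{lemma}\label{lem:length}
Let $\Omega$ be a set of definable endomorphisms of a definable abelian group $W$ of dimension $n$. If all products of some fixed length of members of $\Omega$ have finite image, then so do all products of length $n$.
\end{lemma}

\begin{proof}
Let $W_j$ be a maximal sum of the images of products of length $j$, with $W_0=W$. Then $W_{j+1}\lesssim W_j$, and $W_{j+1}$ is commensurable with a maximal sum of the groups $\omega W_j$, $\omega\in\Omega$. So once the dimension of $W_j$ fails to drop, it stays constant. It is eventually $0$, and hence $W_n$ is finite.
\end{proof}

Call a definable endomorphism \emph{almost nilpotent} if one of its powers has finite image. By Lemma \ref{lem:length} the $n$-th power will do, so this is a definable condition in definable families.

\section{The enveloping ring and its commutant}\label{sec:envelope}

\subsection{Consequences of irreducibility}

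A definable subgroup $W$ is \emph{almost invariant} under a set of endomorphisms if $xW\lesssim W$ for each $x$ in the set.

\begin{lemma}\label{lem:irred}
Assume Hypothesis \emph{\ref{hyp}}.
\begin{itemize}
\item[(a)] Let $M\geqslant L$ be a definable Lie ring of endomorphisms of $V$. Then every nonzero element of $M$ has infinite image.
\item[(b)] An infinite almost $L$-invariant subgroup $W$ has finite index in $V$.
\item[(c)] Some finite tuple of elements of $V$ has zero annihilator in $L$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $V$ is infinite, because $L$ is.

(a) The elements of $M$ with finite image form a definable ideal $J$. The definable subgroup $\{v: Jv\text{ is finite}\}$ is $L$-invariant, since $Jyv\subseteq yJv+Jv$ for $y\in L$. It has finite index by Lemma \ref{lem:bi}(a), so it equals $V$. By Lemma \ref{lem:bi}(b), the submodule $JV$ is finite. Hence it is zero.

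(b) The definable subgroup $\{v:Lv\lesssim W\}$ is $L$-invariant, since $Lyv\subseteq yLv+Lv$. By Lemma \ref{lem:bi}(a), applied to $L\times W\to V/W$, it contains a subgroup of finite index in $W$. So it equals $V$.

Now apply Lemma \ref{lem:bi}(a) to $V\times L\to V/W$. It shows that the definable ideal $J=\{x\in L:xV\lesssim W\}$ has finite index in $L$. By parts (b) and (c) of the same lemma, $JV\lesssim W$ and $JV$ is definable. Being a nonzero submodule, it equals $V$.

(c) Choose a tuple whose annihilator $C$ has least dimension. Then $Cv$ is finite for every $v$. By Lemma \ref{lem:bi}(a), a subgroup of finite index in $C$ consists of maps with finite image. So $C$ is finite by (a), and a longer tuple has zero annihilator.
\end{proof}

\subsection{Definability of the commutant}

\begin{lemma}\label{lem:commutant}
Under the assumptions of Theorem \emph{\ref{th:linear}}, the commutant $D$ is a definable division ring. Either Hypothesis \emph{\ref{hyp}} holds for some $p$, or the centre of $D$ contains $\mathbb{Q}$.
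\end{lemma}

\begin{proof}
The kernel and image of multiplication by a prime are definable submodules. So either Hypothesis \ref{hyp} holds, or $V$ is uniquely divisible. Let $W=Lv_1+\dots+Lv_m$ be a maximal sum of the groups $Lv$. We claim that the $v_j$ can be chosen so that $W=LV$.

If $V$ is uniquely divisible, Lemma \ref{lem:uniform} gives an integer $N\geqslant1$ with $N\cdot Lv\subseteq W$ for all $v$. Then $LV=L(NV)\subseteq W$.

If $pV=0$, then $W$ is infinite by Lemma \ref{lem:bi}(a) and Lemma \ref{lem:irred}(a). It is almost invariant, because $yLv\subseteq Lyv+Lv$. So it has finite index, and adding finitely many further summands gives $W=LV$.

In both cases $W$ is a nonzero definable submodule, so $W=V$. Every $d\in D$ is now given by the rule $\sum x_jv_j\mapsto\sum x_jw_j$, where $w_j=dv_j$. The tuples $(w_j)$ for which this rule defines an element of $D$ form a definable set. So $D$ is definable, and Schur's argument shows that it is a division ring.
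\end{proof}

It remains to show, under Hypothesis \ref{hyp}, that the centre of $D$ is infinite. The centre of the enveloping ring $R$ lies in the centre of $D$, and this is where we shall look for scalars.

\subsection{The restricted hull}

\begin{fact}[{Jacobson \cite[\S V.7]{Jacobson}}]\label{fact:Jacobson}
In an associative ring of characteristic $p$, we have $\ad(x^p)=(\ad x)^p$, and $(x+y)^p-x^p-y^p$ is a sum of commutators of length $p$ in $x$ and $y$.

Let $\mathfrak{g}$ be a Lie algebra of linear operators in characteristic $p$, closed under $p$-th powers, with an ordered basis. Then the associative algebra generated by $\mathfrak{g}$ and $1$ is spanned by the ordered monomials in that basis with all exponents less than $p$.
\end{fact}

Assume Hypothesis \ref{hyp}. The first formula gives
\begin{equation}\label{eq:hull}
[\cL,\cL]\subseteq L.
\end{equation}
By the second, $x\mapsto x^p$ is additive on $\cL$ modulo $L$, and it maps $\cL_k$ into $\cL_{k+1}$. By induction on $j\geqslant1$,
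\begin{equation}\label{eq:additive}
x\mapsto x^{p^j}\ \text{ induces an additive surjection }\ \cL_k\longrightarrow\cL_{k+j}/\cL_{j-1}.
\end{equation}
In particular $\cL_k=\{x_0+x_1^p+\dots+x_k^{p^k}:x_i\in L\}$, and this is a definable Lie ring.

Fix $e\geqslant1$ with $p^e\geqslant\dim V$. By Lemmas \ref{lem:length} and \ref{lem:irred}(a), an almost nilpotent element $x\in\cL$ satisfies $x^{p^e}=0$. Hence
\begin{equation}\label{eq:pretorus}
\text{a commutative definable $A\leqslant\cL_k$ is a pretorus unless $A^{[p^e]}$ is finite.}
\end{equation}

\section{Finite tori and the proof of Theorem \ref{th:torus}}\label{sec:torus}

\subsection{Almost unipotent actions}

Let $M$ be a definable Lie ring of endomorphisms of a definable elementary abelian $p$-group $W$. Call $M$ \emph{almost unipotent} if there are a subgroup $M_1$ of finite index and an integer $r$ such that every product of $r$ elements of $M_1$ has finite image.

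\begin{lemma}\label{lem:minus}
Let $Y\leqslant W$ be almost $M$-invariant. There is an almost $M$-invariant subgroup $Y^-\lesssim Y$ with the following properties.
\begin{itemize}
\item[(a)] $xY\lesssim Y^-$ for all $x$ in some subgroup of finite index in $M$.
\item[(b)] If $z$ is a definable endomorphism and $zY^-$ is infinite, then the subgroup $\{x\in M:zxY\text{ is finite}\}$ has infinite index in $M$.
\end{itemize}
\end{lemma}

\begin{proof}
For a definable subgroup $M_1$ of finite index, let $Y(M_1)$ be a maximal sum of the groups $xY$, $x\in M_1$. Choose $M_1$ to minimise its dimension, and put $Y^-=Y(M_1)$. Then (a) holds, and $Y^-\sim Y(M_2)$ for every definable $M_2$ of finite index in $M_1$. This gives (b).

For $d\in M$, take $M_2=\{x\in M_1:[d,x]\in M_1\}$. If $x\in M_2$, then $dxY\subseteq[d,x]Y+xdY\lesssim Y^-$. Hence $dY^-\lesssim Y^-$.
\end{proof}

\begin{corollary}\label{cor:notunip}
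Under Hypothesis \emph{\ref{hyp}}, $L$ is not almost unipotent on $V$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:minus}(a) and Lemma \ref{lem:irred}, the group $V^-$ is infinite and hence of finite index. By Lemma \ref{lem:minus}(b), a product with infinite image can always be extended on the right, by an element of any given subgroup of finite index, to another product with infinite image.
\end{proof}

\subsection{An Engel theorem}

The next lemma and its proof are a version of Jacobson's theorem on weakly closed sets \cite[Chapter II]{Jacobson}.

\begin{lemma}\label{lem:weak}
Let $\Omega$ be a set of almost nilpotent endomorphisms of $W$, closed under commutators and change of sign. If $n=\dim W$, then every product of $n$ members of $\Omega$ has finite image.
\end{lemma}

\begin{proof}
Choose a maximal subset $\Omega'$ that is closed under these operations and satisfies the conclusion. It contains all members of $\Omega$ with finite image.

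Suppose that $\omega\in\Omega\smallsetminus\Omega'$. An iterated commutator of $\omega$ with $2n$ members of $\Omega'$ has finite image, and so lies in $\Omega'$. Replacing $\omega$ by a suitable iterated commutator, we may therefore assume that $[\omega',\omega]\in\Omega'$ for all $\omega'\in\Omega'$. Then $\Omega'\cup\{\pm\omega\}$ is closed.

A product of $n^2$ of its members has either $n$ consecutive factors $\pm\omega$, or at least $n$ factors from $\Omega'$. In the second case we move the factors $\omega$ to the right; every resulting term still has at least $n$ factors from $\Omega'$. In both cases the image is finite. By Lemma \ref{lem:length}, this contradicts maximality.
\end{proof}

A map between $\bF_p$-spaces is \emph{polynomial} if its restrictions to finite subspaces are given by polynomials of bounded degree. A subset of an $\bF_p$-space is \emph{thick} if it contains the zero set of a polynomial map $f$ into a finite space with $f(0)=0$. Here $f$ need not be definable.

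Finite intersections of thick sets are thick. So are preimages of thick sets under polynomial maps that fix $0$. By the Chevalley--Warning theorem, a thick set contains a nonzero element of every infinite subspace.

\begin{lemma}\label{lem:Engel}
Suppose that $M=\bigoplus_\gamma M_\gamma$ is graded by a finite abelian group, with definable components. If the almost nilpotent elements of each $M_\gamma$ form a thick subset of $M_\gamma$, then $M$ is almost unipotent.
\end{lemma}

\begin{proof}
If the sequence $W,W^-,W^{--},\dots$ reaches a finite group, we are done by Lemma \ref{lem:minus}(a). So suppose that there is an infinite almost invariant subgroup $Y$ with $Y^-\sim Y$. We construct homogeneous elements $y_1,y_2,\dots$ such that, for each $j$,
\begin{itemize}
\item every Lie monomial in $y_1,\dots,y_j$ is almost nilpotent, and
\item $y_1\cdots y_jY$ is infinite.
\end{itemize}
For $j=\dim W$ this contradicts Lemma \ref{lem:weak}.

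Given $y_1,\dots,y_j$, the definable subgroup $A=\{x\in M:y_1\cdots y_jxY\text{ is finite}\}$ has infinite index, by Lemma \ref{lem:minus}(b). So some $M_\gamma$ contains an infinite subspace $P$ with $P\cap A=0$.

A Lie monomial in $y_1,\dots,y_j,y$ that involves $y$ defines a polynomial map from $M_\gamma$ to a single homogeneous component, and this map fixes $0$. Hence finitely many such monomials are simultaneously almost nilpotent for all $y$ in a thick set, and so for some nonzero $y\in P$. By saturation there is $y_{j+1}\in M_\gamma\smallsetminus A$ for which they are all almost nilpotent.
\end{proof}

\subsection{Proof of Theorem \ref{th:torus}}

Suppose that there is no pretorus. We shall find a maximal \emph{finite} torus and use its weights to contradict Corollary \ref{cor:notunip}.

\begin{itemize}
\item[(a)] If $Y\leqslant\cL_k$ is a commutative subgroup, definable or not, then $Y^{[p^{e+1}]}$ is finite.
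\end{itemize}
Among the centralisers in $\cL_k$ of finite subsets of $Y$, let $C$ have least dimension. Then $Y$ lies in the definable subring $Z=\{x\in C:[x,C]\text{ is finite}\}$. By Lemma \ref{lem:bi}(b), $[Z,Z]$ is finite. So its centraliser $Z_1$ in $Z$ has finite index, and is nilpotent of class at most $2$.

By Fact \ref{fact:Jacobson}, the elements $x^p$ with $x\in Z_1$ centralise $Z_1$, and
\[
A=\{x^p+d:\ x\in Z_1,\ d\in[Z_1,Z_1]\}
\]
is a commutative definable subgroup of $\cL_{k+1}$. By (\ref{eq:pretorus}), $A^{[p^e]}$ is finite. It contains $(Y\cap Z_1)^{[p^{e+1}]}$, and (a) follows.

\begin{itemize}
\item[(b)] The dimensions of the $\cL_k$ are bounded.
\end{itemize}
Take a tuple $v_1,\dots,v_m$ as in Lemma \ref{lem:irred}(c). Its annihilator $A_k$ in $\cL_k$ is a subring of codimension at most $m\dim V$. By (\ref{eq:hull}), $[A_k,A_k]\subseteq A_k\cap L=0$. So $A_k^{[p^e]}$ is finite, and (\ref{eq:additive}) gives
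\[
\dim\cL_{k+e}\leqslant\dim\cL_{e-1}+m\dim V.
\]
This proves (b).

Fix $G=\cL_k$ of largest dimension, with $k\geqslant1$. It has finite index in each later $\cL_j$. Consider the commutative subgroups $\fs\leqslant G$ with $\fs^{[p]}=\fs$. There is a maximal one by Zorn's Lemma, and it is finite by (a). Fix it, and let $M$ be its centraliser in $G$.

\begin{itemize}
\item[(c)] $M$ is almost unipotent on $V$.
\end{itemize}
Suppose that $x\in M$ has $x^{p^j}\in G$ for all $j$. Let $Y$ be the group generated by $\fs$ and these powers. By (a), the descending chain $Y^{[p^j]}$ stabilises. Its last term contains $\fs$, so it equals $\fs$ by maximality. Thus $x^{p^N}\in\fs$ for all large $N$.

By saturation there are $J$ and $N$ such that $x^{p^N}\in\fs$ whenever $x\in M$ and $x^{p^j}\in G$ for all $j\leqslant J$. Let $\pi\colon\cL\to\fs$ be any additive projection. The conditions
\[
x^{p^j}\in G\quad(j\leqslant J),\qquad\pi(x^{p^N})=0
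\]
define a thick subset of $M$, because $\cL_{k+J}/G$ and $\fs$ are finite. Its elements satisfy $x^{p^N}=0$. Now (c) follows from Lemma \ref{lem:Engel}, with the trivial grading.

\begin{itemize}
\item[(d)] $L$ is almost unipotent on $V$.
\end{itemize}
Choose a power $q>1$ of $p$ with $s^q=s$ for all $s\in\fs$. The definable Lie ring $L'=L\otimes\bF_q$ acts on $V\otimes\bF_q$, and it is graded by the weights of $\fs$:
\[
L'=\bigoplus_{\gamma\in\Hom(\fs,\bF_q)}L'_\gamma,\qquad L'_\gamma=\{y:[s,y]=\gamma(s)y\text{ for all }s\in\fs\}.
\]
If $y\in L'_\gamma$, then $y^p\in G\otimes\bF_q$ by Fact \ref{fact:Jacobson}, and $[s,y^p]=p\gamma(s)y^p=0$. So $y^p\in M\otimes\bF_q$.

Let $M_1$ be a subgroup of finite index in $M$ that witnesses (c). Every element of $M_1\otimes\bF_q$ is almost nilpotent, and the condition $y^p\in M_1\otimes\bF_q$ defines a thick subset of $L'_\gamma$. By Lemma \ref{lem:Engel}, $L'$ is almost unipotent. Hence so is $L$.

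Statement (d) contradicts Corollary \ref{cor:notunip}. \hfill$\square$

\section{Weights and their fields}\label{sec:weights}

\subsection{A field lemma}

\begin{lemma}\label{lem:field}
Let $A$ be an infinite definable group of commuting endomorphisms of a definable elementary abelian $p$-group $W$. Suppose that every nonzero element of the ring $O$ generated by $A$ is injective. Then $O$ is a definable perfect field, acting definably on $W$. Moreover, some finite sum $\sum\lambda_jA$ with $\lambda_j\in O$ has finite index in $O$.
\end{lemma}

\begin{proof}
Evaluation at a nonzero element of $W$ shows that the definable groups $\sum\lambda_jA$ have dimension at most $\dim W$. Let $B$ be one of largest dimension. For $0\ne\lambda\in O$ we have $\lambda B\lesssim B$, and so $\lambda B\sim B$ by dimension. Hence $\kappa B\sim B$ for every nonzero $\kappa$ in the field of fractions $K$ of $O$. In particular every element of $K$ has the form $a/b$ with $a,b\in B$, and so $K$ is a definable field.

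Apply Lemma \ref{lem:bi}(a) to the multiplication $K\times B\to K/B$. We get $KB_0\lesssim B$ for some $B_0\ne0$, so $B$ has finite index in $K$. The infinite ring $O$ then acts on the finite group $K/O$. Hence $\lambda K\subseteq O$ for some $\lambda\ne0$, and $O=K$. The action on $W$ is definable, since $O$ is a finite union of cosets of $B$.

Finally, the subfield of $p$-th powers has the same dimension as $K$. It therefore has finite index, and equals $K$.
\end{proof}

\subsection{The weight decomposition}

The following lemma is our counterpart of the weight decomposition and Multiplicity Formula of \cite{Borovik}.

\begin{lemma}\label{lem:weights}
Let $\ft$ be a definable group of commuting endomorphisms of a definable elementary abelian $p$-group $W$. There are a definable subgroup $\ft_1$ of finite index and an integer $j$ such that the ring $\Lambda$ generated by $\ft_2=\ft_1^{[p^j]}$ is a finite product of definable perfect fields. On each of these fields, $\ft_2$ has image either zero or infinite.

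Consequently $W=W_0\oplus W_1\oplus\dots\oplus W_s$, where $\ft_2W_0=0$ and each $W_i$ with $i\geqslant1$ is a definable one-dimensional space over an infinite factor of $\Lambda$.
\end{lemma}

\begin{proof}
We first show that $W$ has a finite series of definable $\ft$-submodules in which each factor is of one of two kinds:
\begin{itemize}
\item[(i)] it is killed by a definable subgroup of finite index in $\ft$;
\item[(ii)] $\ft$ has infinite image on it and generates a field.
\end{itemize}
Finite modules are of kind (i). By induction on dimension, it suffices to treat an infinite definable submodule $U$ of least dimension. Each polynomial in elements of $\ft$ has either finite image or finite kernel on $U$. Put $\ft_0=\{t\in\ft:tU\text{ is finite}\}$.

Suppose that $\ft_0$ has finite index in $\ft$. By Lemma \ref{lem:bi}, the definable submodule $U'=\{u\in U:\ft_0u\text{ is finite}\}$ has finite index, and $\ft_0U'$ is finite. All factors of the series $0\leqslant\ft_0U'\leqslant U'\leqslant U$ are of kind (i).

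Suppose that $\ft_0$ has infinite index. Any finite submodule of $U$ is then killed by some $t\in\ft\smallsetminus\ft_0$. So it has bounded order, by Lemma \ref{lem:uniform}. Let $N$ be the largest finite submodule. A polynomial with finite image is zero on $U/N$, and one with finite kernel is injective on $U/N$. By Lemma \ref{lem:field}, $U/N$ is of kind (ii). This completes the construction of the series.

Let $\ft_1$ be a definable subgroup of finite index that kills all factors of kind (i), and let $\Lambda_1$ be the ring it generates. On a nonzero factor of kind (i), $\Lambda_1$ acts as $\bF_p$. On a factor of kind (ii) it acts as a field, by Lemma \ref{lem:field}. So a finite product of maximal ideals of $\Lambda_1$ is zero. Its radical $J$ is therefore nilpotent, and $\Lambda_1/J$ is a finite product of fields.

For large $j$, the homomorphism $\lambda\mapsto\lambda^{p^j}$ has kernel $J$, and its image is the ring $\Lambda$ generated by $\ft_2$. Thus $\Lambda\simeq\Lambda_1/J$, and $\ft_2$ has zero or infinite image in each factor. The idempotents of $\Lambda$ are definable endomorphisms. Applying Lemma \ref{lem:field} to their images finishes the proof.
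\end{proof}

\subsection{Proof of Theorem \ref{th:three}}

Put $A_i=\alpha_i(\ft)$. These groups are infinite: otherwise $E_i$ would be finitely generated as a ring, and so finite. By Lemma \ref{lem:field}, the fields $E_i$ are perfect. The relation between the $\alpha_i$ shows that any two of the fields generate $S$.

Call a subset of $S$ \emph{small} if it lies in a finite dimensional $E_1$-subspace. For subgroups of $S$, write $X\preceq Y$ if $X\subseteq Y+U$ with $U$ small. This relation is transitive, and is preserved by finite sums and by multiplication by elements of $S$. It is implied by $X\lesssim Y$. Let $I$ be the ideal of all $s\in S$ such that $sS$ is small. We must show that $I=S$; suppose not.

\begin{itemize}
\item[(a)] There is a definable subgroup $Y$ such that $X\preceq Y$ for every finite dimensional $E_2$-subspace $X$ of $S$.
\end{itemize}
We have $A_2\preceq A_3\preceq A_2$. By Lemma \ref{lem:field}, there are finitely many $a_l\in E_2$ and $b_j\in E_3$ with $E_2\preceq\sum a_lA_2$ and $E_3\preceq\sum b_jA_3$. Put $Y=\sum b_jE_2$. Then $E_3\preceq\sum b_jA_2\subseteq Y$. For $b\in E_3$ it follows that
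\[
bE_2\ \preceq\ \sum ba_lA_3\ \subseteq\ \sum a_lE_3\ \preceq\ \sum a_lY\ \subseteq\ Y.
\]
Since $E_3$ spans $S$ over $E_2$, this proves (a).

\begin{itemize}
\item[(b)] $S/I$ is finite dimensional over $E_2$.
\end{itemize}
Let $X$ be a finite dimensional $E_2$-subspace with $X\cap I=0$. Choose a small $E_1$-subspace $U$ with $X\subseteq Y+U$, and enlarge it so that $\dim(X\cap U)$ is as large as possible. For $a\in E_2$ we then have
\[
a(X\cap U)\subseteq X\cap(U+aU)\lesssim X\cap U.
\]
By Lemma \ref{lem:bi}(a), there is a subgroup $X_0$ of finite index in $X\cap U$ for which $E_2X_0$ is small. As $E_2$ spans $S$ over $E_1$, we get $X_0\subseteq I$, and so $X_0=0$. Thus $X\cap U$ is finite. Since $X/(X\cap U)$ embeds in $(Y+U)/U$, we have $\dim X\leqslant\dim Y$. This bounds $\dim_{E_2}X$, and (b) follows.

Write $S=X\oplus I$, where $X$ is a finite dimensional $E_2$-subspace containing $1$, with basis $x_1,\dots,x_r$. Put $Z=X+\sum E_1x_j$ and $N=Z\cap I$.

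\begin{itemize}
\item[(c)] $I=NS$, and $\dim_{E_1}zS$ is bounded for $z\in N$.
\end{itemize}
The group $X+NS$ contains $1$ and is stable under $E_2$. It is also stable under $E_1$, because $E_1x_j\subseteq Z=X+N$. So it equals $S$, and $I=NS$.

The inequality $\dim_{E_1}sS\leqslant c$ says that $sE_2\subseteq\sum_{i=1}^cE_1su_i$ for some $u_1,\dots,u_c\in E_2$. This is a definable condition on $s$ in any definable subset of $S$. For every $z\in Z$, it holds for $s=z-x$ with some $x\in X$ and some $c$. By saturation one value of $c$ serves for all $z\in Z$. If $z\in N$, then necessarily $x=0$. This proves (c).

\begin{itemize}
\item[(d)] $I=I^2$.
\end{itemize}
The map $s\mapsto s^p$ is surjective on $S$, because $S$ is generated by perfect fields. By (b), it is bijective on $S/I$. So each element of $I$ is the $p$-th power of an element of $I$.

\begin{itemize}
\item[(e)] $I$ is small.
\end{itemize}
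By (c), Lemma \ref{lem:rank} applies over $E_1$ to $N$, acting on $S$ by multiplication. It gives a small ideal $U=\sum z_jS$ and an ideal $S_0=\bigcap\operatorname{Ann}(z_j)$ of finite codimension over $E_1$, such that $IS_0\subseteq U$.

By (d), the image of $I$ in the finite dimensional commutative algebra $S/S_0$ is an idempotent ideal, and so it is principal. Choose $s\in I$ with $I\subseteq sS+S_0$. Then $I=I^2\subseteq sS+U$, and this is small.

Now $S=X+I$ is definable, and hence finite dimensional over $E_1$. So $I=S$ after all. \hfill$\square$

\section{Linearisation}\label{sec:linear}

We now prove Theorems \ref{th:linear} and \ref{th:simple}. By Lemma \ref{lem:commutant}, for Theorem \ref{th:linear} we may assume Hypothesis \ref{hyp}, and it suffices to show that the centre of $R$ is infinite.

\subsection{A linear form with a finite dimensional orbit}

Let $\ft$ be a pretorus, given by Theorem \ref{th:torus}. An element $t\in\ft$ acts on $V\oplus L$ as $(t,\ad t)$, and this is compatible with $p$-th powers. Apply Lemma \ref{lem:weights} to this action, and replace $\ft$ by the resulting group $\ft_2\leqslant\cL$, which is still infinite. We obtain a product $\Lambda$ of perfect fields, and decompositions
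\[
V=V_0\oplus V_1\oplus\dots\oplus V_s,\qquad L=L_0\oplus L_1\oplus\dots\oplus L_r.
\]
Here $\ft$ kills $V_0$ and $L_0$, and every other summand is a one-dimensional space over an infinite factor of $\Lambda$. Since $\ft$ acts nontrivially on $V$, we have $s\geqslant1$.

Identify $V_1$ with its field $K$. Let $\mu\colon\Lambda\to K$ be the quotient map, and $\varphi\colon V\to K$ the projection. The group $V^*$ of all additive maps $V\to K$ is a $K$-vector space, and $R$ acts on it $K$-linearly by composition. The spaces $\Hom_\Lambda(V,K)$ and $\Hom_\Lambda(L,K)$ are finite dimensional over $K$, since their members vanish on $V_0$ and $L_0$ respectively.

\begin{lemma}\label{lem:first}
The maps $\varphi d$, for $d\in\cL$, span a finite dimensional $K$-subspace of $V^*$.
\end{lemma}

\begin{proof}
We begin with elements of $L$. Put $B(x,v)=\varphi(xv)$ for $x\in L$ and $v\in V$. For $t\in\ft$ we have
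\begin{equation}\label{eq:weights}
B([t,x],v)+B(x,tv)=\mu(t)B(x,v).
\end{equation}
It suffices to show that, on each block $L_i\times V_j$, the maps $B(x,\cdot)$ span a finite dimensional $K$-space.

If $i=0$, then $B(x,\cdot)\in\Hom_\Lambda(V,K)$ by (\ref{eq:weights}). If $j=0$, then $B(\cdot,v)\in\Hom_\Lambda(L,K)$. So on this block $B(x,v)=\sum_l\psi_l(x)c_l(v)$, with finitely many $\psi_l$ and $c_l$.

Now let $i,j\geqslant1$, and suppose that the restriction $B'$ of $B$ to this block is nonzero. Identify $L_i$ and $V_j$ with their fields $E_2$ and $E_3$, and put $E_1=K$. These three fields act on biadditive maps $E_2\times E_3\to E_1$, through the two arguments and the value, and the actions commute. Let $S$ be the ring they generate on the module generated by $B'$.

Two elements of $S$ are equal exactly when they agree on $B'$. So $S$ is locally definable, being the union of the sets of sums of at most $m$ products $e_1e_2e_3$, for $m=1,2,\dots$. By (\ref{eq:weights}), Theorem \ref{th:three} applies, with $\alpha_1=-\mu$ and with $\alpha_2,\alpha_3$ the weights of $\ft$ on $L_i$ and $V_j$. Let $s_1,\dots,s_m$ be a $K$-basis of $S$. For $a\in E_2$ we get
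\[
B'(a,\cdot)=(aB')(1,\cdot)\in\sum_l K\,(s_lB')(1,\cdot),
\]
as required.

Finally, let $d\in\cL$. The idempotent $\varepsilon\in\Lambda$ with kernel $V_0\oplus L_0$ is a polynomial without constant term in elements of $\ft$, say $\varepsilon=f(t_1,\dots,t_m)$. Put
\[
d'=d-f(\ad t_1,\dots,\ad t_m)d.
\]
By (\ref{eq:hull}), $d-d'\in L$. For $t\in\ft$ we have $[t,d']=(1-\varepsilon)[t,d]\in L_0$, and so $[t^p,d']=(\ad t)^pd'=0$. As $\Lambda$ is perfect, it is generated by $\ft^{[p]}$. Hence $d'$ commutes with $\Lambda$ on $V$, and $\varphi d'\in\Hom_\Lambda(V,K)$.
\end{proof}

\begin{lemma}\label{lem:orbit}
The $K$-span of $\varphi R$ is finite dimensional.
\end{lemma}

\begin{proof}
Let $\mathfrak{g}$ be the $K$-span of the operators $\psi\mapsto\psi d$ on $V^*$, for $d\in\cL$. By Fact \ref{fact:Jacobson}, it is a Lie algebra closed under $p$-th powers. By Lemma \ref{lem:first}, the annihilator $\mathfrak{a}$ of $\varphi$ in $\mathfrak{g}$ has finite codimension $c$.

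Extend a basis of $\mathfrak{a}$ to a basis of $\mathfrak{g}$, ordered so that in an ordered monomial the elements of $\mathfrak{a}$ act first. Every ordered monomial that involves an element of $\mathfrak{a}$ kills $\varphi$. By Fact \ref{fact:Jacobson}, the span of $\varphi R$ has dimension at most $p^c$.
\end{proof}

\subsection{Proof of Theorem \ref{th:linear}}

\begin{fact}[{Posner's Theorem, see \cite[\S1.7]{Rowen}}]\label{fact:Posner}
Let $R$ be a prime ring with identity and centre $Z$, which embeds in a matrix algebra over a field. Then $R$ embeds in its central localisation, and this is a finite dimensional algebra over the field of fractions of $Z$.
\end{fact}

By Lemma \ref{lem:orbit}, the $K$-span of $\varphi R$ contains a minimal nonzero $R$-invariant $K$-subspace $M$, which is finite dimensional. The members of $M$ are definable maps. Their common kernel is a proper definable $L$-submodule of $V$, so it is zero. Hence $R$ acts faithfully on $M$.

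Thus $R$ embeds in a matrix algebra over $K$, and its $K$-span there is a simple algebra, because $M$ is irreducible. If $aRb=0$ with $a,b\in R$, the same relation holds for that span, and so $a=0$ or $b=0$. Therefore $R$ is prime.

If the centre of $R$ were finite, $R$ would be finite by Fact \ref{fact:Posner}. But $R$ contains $L$. So the centre of $R$ is infinite, and hence so is the centre of $D$. The latter is a definable field over which $V$ is a definable vector space. So $V$ is finite dimensional over it. \hfill$\square$

\subsection{Proof of Theorem \ref{th:simple}}

The centre of $L$ is a proper definable ideal, so the adjoint action is faithful. Apply Theorem \ref{th:linear} to this action, and let $K$ be the centre of the centroid. The bracket is $K$-linear in one variable, and so in both. Thus $L$ is a finite dimensional Lie algebra over $K$.

Its $K$-ideals are definable, so it is simple, and $L=[L,L]$. For $c,c'$ in the centroid we have $cc'[x,y]=[cx,c'y]=c'c[x,y]$. Hence the centroid is commutative, and equals $K$. \hfill$\square$

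\subsection{Proof of Corollary \ref{cor:finite}}

If the dimensions are unbounded, take a nonprincipal ultraproduct of a sequence in which they tend to infinity. It is infinite, and definably simple by \L o\'s's Theorem. By Theorem \ref{th:simple}, it is an algebra of some finite dimension $d$ over a definable field. By \L o\'s's Theorem again, almost every factor has dimension $d$ over a subfield of its centroid. This is a contradiction. \hfill$\square$

\section{Historical and other comments}

\subsection{Where the ingredients come from}

The route from weights, through the enveloping ring, to its centre is Borovik's \cite{Borovik}. His bound on the size of the matrices comes from counting the weights of finite groups. Ours comes from the three fields attached to three weights with sum zero, together with Lemma \ref{lem:orbit}. The proof of that lemma is the classical estimate for the dimension of an induced module of a restricted Lie algebra.

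Lemma \ref{lem:uniform} is a form of the chain condition for finite-dimensional groups \cite{Wagner}. Working with almost invariant subgroups and almost centralisers follows Hempel \cite{Hempel} and, for Lie rings, Invitti \cite{Invitti}. Lemma \ref{lem:rank} is a weak form of Flanders's theorem on spaces of matrices of bounded rank \cite{Flanders}. Lemma \ref{lem:field} is a variant of Zilber's Field Theorem, close to the versions in \cite{Wagner,Deloro}. The characteristic $0$ case of Theorem \ref{th:simple} is Invitti's, and is included here only because it costs a few lines.

\subsection{The assumptions are needed}

\begin{enumerate}
\item \emph{Finite dimension.} Let $(K,\partial)$ be a differentially closed field of characteristic $0$. With the bracket $[a,b]=a\,\partial b-b\,\partial a$, it is a simple $\omega$-stable Lie ring. Its centroid is the field of constants, over which it is infinite dimensional.
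\item \emph{The Lie identities.} Let $K$ be an algebraically closed field of characteristic $p$. The product $x*y=x^py$ makes $K$ a simple nonassociative ring of Morley rank $1$, and its centroid is $\bF_p$.
\item \emph{Infinitude of $L$.} A pure nonzero vector space over $\bF_p(t)$ is strongly minimal and interprets no infinite field. It is definably irreducible under the finite Lie ring $\bF_p\,t$.
\end{enumerate}

\subsection{Back to groups}

Our proof uses the fact that a torus splits the acting Lie ring itself into finitely many weight spaces. An abstract group has no such decomposition, and nothing here applies directly to groups.

\begin{problem}
Does Theorem \emph{\ref{th:linear}} remain true when the Lie ring is replaced by an infinite definable group which has no proper definable subgroups of finite index?
\end{problem}

\end{document}
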